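\documentclass[10pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\bx{\mathbf{x}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title{Finite time blow-up for defocusing wave equations\\ in Sobolev admissible domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent For every $p>3$ we construct a bounded Sobolev admissible domain in $\R^3$, smooth except at one boundary point, in which the defocusing Dirichlet problem $\partial_t^2u-\Delta u+|u|^{p-1}u=0$ blows up in finite time. The data are real, smooth, compactly supported and of arbitrarily small energy, and the blow-up is stable under axisymmetric perturbations. Thus $p\le3$ is the exact range of global regularity on arbitrary domains, although on smooth domains global regularity holds up to $p=5$.
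\end{abstract}

\section{Introduction}

We study whether an irregular boundary can by itself destroy the well-posedness of a nonlinear wave equation. The model is the real defocusing equation in a bounded domain $\Omega\subset\R^3$,
\begin{equation}\label{NLW}
\partial_t^2u-\Delta u+f(u)=0,\quad f(u)=|u|^{p-1}u,\qquad u|_{\partial\Omega}=0,\qquad (u,\partial_tu)(0)=(u_0,u_1),
\end{equation}
with conserved energy $\int_\Omega\frac12|\partial_tu|^2+\frac12|\nabla u|^2+\frac1{p+1}|u|^{p+1}$.

Dekkers, Rozanova-Pierrat and Teplyaev~\cite{DRT} ask how large the class of domains for a theory of nonlinear waves can be. They solve the strongly damped Westervelt equation globally, for small data, on all Sobolev admissible domains, a class which allows fractal boundaries. Their method replaces $H^2(\Omega)$ by the domain of the Laplacian, which still embeds in $L^\infty(\Omega)$. The same space gives local strong solutions of~\eqref{NLW} on every bounded domain. The question is whether they are global.

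For $p\le3$ they are, on every domain, by the Sobolev inequality alone~\cite{Segal,Lions}. For $3<p\le5$ global regularity is known in $\R^3$~\cite{Jorgens,Grillakis}, outside smooth strictly convex obstacles~\cite{SS}, and, by the theorem of Burq, Lebeau and Planchon~\cite{BLP}, in all smooth bounded domains. These proofs use dispersion. Irregular geometry and rough coefficients can localize waves~\cite{SGM,CZ}, but a failure of linear estimates does not decide the nonlinear problem. Blow-up for defocusing wave equations has been obtained in the whole space in energy-supercritical cases: for systems by Tao~\cite{Tao1}, and for real scalar equations in dimensions at least four in~\cite{CIP,SWZ}. We know of no earlier example in an energy-subcritical or critical case.

\begin{theorem}\label{main}
Let $p>3$. There exist $\varkappa>0$ and a bounded axisymmetric Sobolev admissible domain $\Omega\subset\R^3$, with $\partial\Omega\setminus\{0\}$ of class $C^\infty$, having the following property. For every $\epsilon>0$ there is $u_1\in C_c^\infty(\Omega)$ such that the strong solution of~\eqref{NLW} with data $(0,u_1)$ has energy less than $\epsilon$ and lifespan $T<\epsilon$, and
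\begin{equation}\label{rate}
\limsup_{t\to T}\|u(t)\|_{L^\infty}=\infty,\qquad
\|\Delta u(t)\|_{L^2}+\|\nabla\partial_tu(t)\|_{L^2}\asymp(T-t)^{-\varkappa}.
\end{equation}
The same holds for all axisymmetric data close to $(0,u_1)$ in $\mathcal D(-\Delta)\times H^1_0(\Omega)$.
\end{theorem}

Consequently, for $p>1$, strong solutions are global on all bounded Sobolev admissible domains of $\R^3$ if and only if $p\le3$.

The domain imitates a self-similar chain of weakly coupled cavities shrinking to a point. A mode excited in one cavity amplifies a mode of higher frequency in the next one, and the remaining energy is released into a reservoir. This is a form of the nonlinear Fermi golden rule~\cite{Sigal,SW}. Amplification needs a seed, and the data contain no usable seeds at high frequency. So each mode, while it grows, seeds the mode two steps ahead by passing through a harmonic resonance. The successive transfers take geometrically decreasing times.

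The idea of embedding a designed cascade of modes into a PDE comes from~\cite{CKSTT,Tao2}. Here the equation is fixed and only the domain is designed. We also borrow the imitation of damping by finitely many oscillators~\cite{FKM}, the prescription of spectra through weak couplings~\cite{CdV}, and the imitation of potentials by small holes~\cite{CM,DM}.

The paper is organized as follows. Section~\ref{s2} gives the functional framework and the model cavity. Section~\ref{s3} proves that an infinite system of ODEs has a robust cascade. Section~\ref{s4} constructs $\Omega$. Section~\ref{s5} reduces~\eqref{NLW} to the ODE system, uniformly up to the blow-up time, and Section~\ref{s6} proves Theorem~\ref{main}. Two linear constructions are carried out in the appendices.

\section{Functional framework and notations}\label{s2}

\subsection{Admissible domains and strong solutions}

\begin{definition}[Sobolev admissible domain~\cite{DRT}]
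A bounded domain $\Omega\subset\R^3$ is Sobolev admissible if it is an $H^1$-extension domain and $\partial\Omega$ is the support of a Borel measure giving mass at most $CR^d$ to balls of radius $R\le1$, for some $d\in(1,3)$.
\end{definition}

Let $\mathcal D(-\Delta)=\{u\in H^1_0(\Omega):\Delta u\in L^2\}$. It embeds in $L^\infty$, by comparison with the Newtonian potential. We write $\|\cdot\|$ for the $L^2$ norm, $u[t]=(u,\partial_tu)(t)$, and
\[
\|u[t]\|_1^2=\|\nabla u\|^2+\|\partial_tu\|^2,\qquad \|u[t]\|_2^2=\|\Delta u\|^2+\|\nabla\partial_tu\|^2 .
\]
A solution is \emph{strong} if $u[\cdot]$ is continuous in $\mathcal D(-\Delta)\times H_0^1$. From now on $p>3$. The map $f:\mathcal D(-\Delta)\to H^1_0$ is Lipschitz on bounded sets, so there is a unique maximal strong solution on some $[0,T)$. It conserves the energy, and $\frac d{dt}\|u[t]\|_2\le p\|u\|_{L^\infty}^{p-1}\|\nabla u\|$. Hence $T<\infty$ implies that both $\|u[t]\|_2$ and $\|u(t)\|_{L^\infty}$ are unbounded.

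Let $\varrho$ be the distance to the $x_3$-axis. Except in the proof of the extension property, \emph{all sets and functions are axisymmetric}, and spectra refer to axisymmetric functions. Functions are extended by zero. On $\{\varrho>c>0\}$ the two-dimensional Sobolev inequality gives $H^1\subset L^P$ for every $P\in[2,\infty)$, compactly on bounded sets.

\subsection{The exponents}

\begin{lemma}\label{expo}
There are an odd non-square integer $m$ and an even integer $M>\sqrt m$ such that $\beta_*=1-\log M/\log m$ lies in $(\frac1{p-1},\frac2{p-1})$ and
\begin{equation}\label{fourier}
\int_0^{2\pi}|\cos\tau|^{p-1}\cos M\tau\,d\tau\ne0,\qquad \int_0^{2\pi}f(\cos\tau)\cos m\tau\,d\tau\neq0 .
\end{equation}
\end{lemma}

\begin{proof}
Recall that $\int_0^{\pi/2}\cos^s\tau\cos j\tau\,d\tau=\pi2^{-s-1}\Gamma(s+1)/\big(\Gamma(1+\frac{s+j}2)\Gamma(1+\frac{s-j}2)\big)$. So~\eqref{fourier} holds if $p$ is not an odd integer, and also if $M<m\le p$. In the first case fix $\beta'$ between $\frac1{p-1}$ and $\min(\frac12,\frac2{p-1})$, take $m$ large, and let $M$ be an even integer nearest to $m^{1-\beta'}$.

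For $p=5$ and $p=7$ take $(m,M)=(3,2)$ and $(7,4)$. For odd $p\ge9$ take $M=m-1$, so that $A_m=1/\beta_*$ lies between $(m-1)\log m$ and $m\log m$. The values $A_5=7.21\ldots$, $A_7=12.62\ldots$, $A_{11}=25.15\ldots$ and these bounds show that the ratio of consecutive $A_m$, over odd non-squares $m\ge5$, is less than $2$. Take the largest such $m$ with $A_m<p-1$.
\end{proof}

Put $r=\sqrt m$, $k_n=r^n$ and $q=(p-1)/2>1$. For a number $\beta$ close to $\beta_*$, to be fixed in Section~\ref{s3}, put
\[
\alpha=\tfrac12-\beta,\quad \gamma=(p-1)\beta-1,\quad \lambda=r^\gamma,\quad \eps_n=k_n^{\gamma-1},\quad g=r^{3-2\beta},\quad h=\frac g{r\lambda},\quad w=\frac{\lambda h}M,\quad \varkappa=\frac{1-\alpha}\gamma .
\]
Then $0<\alpha<\frac12$, $0<\gamma<1$ and $\varkappa>\frac12$. At $\beta=\beta_*$ we have $w=1$, and we write $\lambda_*$ for the value of $\lambda$. Since $(p-2)(1-\alpha)-\gamma=\frac p2-\beta>0$, we can fix $\eta$ such that, for all $\beta$ near $\beta_*$,
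\begin{equation}\label{eta}
\eta_1:=r^{\alpha-1}<\eta<1,\qquad \lambda\eta^{p-1}<\eta_1 .
\end{equation}
At step $n$ the solution will have frequency $k_n$ and amplitude $k_n^\beta$. The step will last a time of order $\lambda^{-n}$.

\subsection{The model cavity}

Set $(\omega_a,\omega_b,\omega_c,\omega_d)=(1,r,M-r,m)$ and $\omega_0=\min(1,\omega_c)$. Given bounded real functions $\varphi_a,\dots,\varphi_d$ on a bounded set $D$, and $Z=(a,b,c,d)\in\mathbb C^4$, let
\[
U_Z=2\Re\big(ae^{-i\tau_1}\varphi_a+be^{-i\tau_2}\varphi_b+ce^{-i(M\tau_1-\tau_2)}\varphi_c+de^{-im\tau_1}\varphi_d\big).
\]
Let $\mathcal H(Z)$ be the mean of $\frac1{p+1}\int_D|U_Z|^{p+1}$ over $(\tau_1,\tau_2)\in\mathbb T^2$. Put $F_a=\partial\mathcal H/\partial\bar a$, and similarly $F_b,F_c,F_d$. These functions are $C^3$ and homogeneous of degree $p$. Translation invariance on $\mathbb T^2$ gives
\begin{equation}\label{MR}
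J:=\Im(\bar cF_c)=\Im(\bar bF_b),\qquad \Im(\bar aF_a)=-MJ-m\Im(\bar dF_d).
\end{equation}
In particular $J=0$ when $b=0$, so $|J|\le C|Z|^{p-1}|b||c|$.

Write $\mathfrak s=|b|+|c|$, $\Phi(a)=|a|^{p-1}(a/|a|)^M$ and $\Psi(a)=|a|^p(a/|a|)^m$. On bounded sets,
\begin{equation}\label{taylor}
\begin{aligned}
F_a&=X|a|^{p-1}a+O(|a|\mathfrak s^2+|d|),& F_b&=X_b|a|^{p-1}b+\Gamma\Phi(a)\bar c+O(\mathfrak s^2+\mathfrak s|d|),\\
F_d&=\Gamma'\Psi(a)+O(\mathfrak s^2+|d|),& F_c&=X_c|a|^{p-1}c+\Gamma\Phi(a)\bar b+O(\mathfrak s^2+\mathfrak s|d|).
\end{aligned}
\end{equation}
This is Taylor's formula, using that $\mathcal H$ is even in $(b,c)$ and that $F_a(0,b,c,0)=0$ (translate $\tau_1$ by $2\pi/M$). By~\eqref{fourier}, the real numbers $X>0$, $X_c$, $\Gamma$, $\Gamma'$ are fixed nonzero multiples of
\[
\int|\varphi_a|^{p+1},\qquad \int|\varphi_a|^{p-1}\varphi_c^2,\qquad \int|\varphi_a|^{p-1}\varphi_b\varphi_c,\qquad\int f(\varphi_a)\varphi_d .
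\]

\begin{lemma}[Model cavity]\label{cavity}
There are a ring $D=\{\varrho_0<\varrho<\varrho_1,\ H/r<x_3<H\}$ with $0<\varrho_0<\varrho_1/r$, and a smooth potential $V_0=\frac1{4\varrho^2}+Q(\varrho)+W(x_3)$ on $\overline D$, such that:
\begin{enumerate}
\item[(i)] $Q>\omega_0^2/2$, $|W|<\omega_0^2/8$ and $16r^2/H^2\le\omega_0^2/4$. The first Dirichlet eigenvalue of $-\partial_3^2+W$ is $0$, and the others are not in $\Q(r)$.
\item[(ii)] The Dirichlet eigenvalues of $-\Delta+V_0$ in $\Q(r)$ are exactly $\omega_a^2,\dots,\omega_d^2$. They are simple, and the squares of their normalized eigenfunctions $\varphi_a,\dots,\varphi_d$ are linearly independent. The only pairs of eigenvalues with ratio $r^2$ are $(\omega_b^2,\omega_a^2)$ and $(\omega_d^2,\omega_b^2)$.
\item[(iii)] $\Gamma\ne0$, $\Gamma'\ne0$ and $X_c\neq\omega_c(M+\lambda_*)X$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{appA}.

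\section{The cascade in the reduced system}\label{s3}

For small $\theta>0$ and any $\sigma\in[\theta^3,2\theta^3]$ put
\[
L=\log\frac1\theta,\quad \ell=L^{-1/(p-2)},\quad \mu=1+g\theta^2+g^2\sigma^2,\quad N_*=L^{-2},\quad \mathsf d=\frac{mXN_*^q}{m-\lambda^2}.
\]
The unknowns are $\bx_j=(z_j,c_j)\in\mathbb C^2$, $j\in\Z$. With $Z_j=(z_j,\theta z_{j+1},c_j,\sigma z_{j+2})$ and a sign $\mathsf d_c=\pm1$, the reduced system is
\begin{equation}\label{R}
\begin{aligned}
2i\dot z_j&=\lambda^j\Big(-\mathsf d z_j+\mu^{-1}\big[F_a(Z_j)+h\theta F_b(Z_{j-1})+h^2\sigma F_d(Z_{j-2})\big]\Big),\\
2i\omega_c\dot c_j&=\lambda^j\big((\mathsf d_c-i)c_j+F_c(Z_j)\big).
\end{aligned}
\end{equation}
We abbreviate it as $\dot\bx_j=\lambda^j(\mathsf L\bx_j+\mathcal N_j(\bx))$, where $\mathsf L$ is the linear part. It is invariant under a shift of $j$ combined with a rescaling of time. Define
\[
\varpi(N)=\tfrac12(XN^q-\mathsf d),\quad \Lambda(N,N')=2\omega_c\big(M\varpi(N)-\lambda\varpi(N')\big)-\mathsf d_c-X_cN^q,\quad G=\frac{\Gamma^2}{1+\Lambda^2}.
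\]
Let $G_*$ be $G$ at $\lambda=\lambda_*$, $\mathsf d=0$, and let
\[
\Theta(E)=\Big(\frac{\lambda_*G_*(E,0)}{4(p-2)G_*(0,E)}\Big)^{1/(p-2)} .
\]
As a function of $E^q$, the ratio $G_*(E,0)/G_*(0,E)$ has derivative $\mathsf d_c(\omega_c(M+\lambda_*)X-X_c)$ at $0$. By Lemma~\ref{cavity}(iii) we can choose $\mathsf d_c$ and $0<E_-<E_+$ so that $\Theta$ is strictly increasing on $[E_-,E_+]$. Now fix $\beta=\beta_*-O(\ell)$ so that
\begin{equation}\label{w}
w=1+\Theta_0\ell,\qquad \Theta_0\text{ is in the middle third of }[\Theta(E_-),\Theta(E_+)],\qquad \lambda\text{ is transcendental}.
\end{equation}
Write $N_j=|z_j|^2$, $\rho_j=|z_j|+\theta^2$ and $B=1+E_+\Theta(E_+)$. Let $\mathcal S$ be the set of sequences such that
\begin{gather*}
N_0\in[E_-,E_+],\qquad |z_1|=L^{-2},\qquad \theta^2L^{-p}\le|z_2|\le\theta^2,\\
|z_j|\le\theta^{5/2}\eta^j\ \ (j\ge3),\qquad N_j\le B\ell(2-\lambda^{j+1})\ \ (j\le-1),\\
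|c_j|\le\theta\ell^q\ \ (j\le-2),\qquad |c_j|\le L\theta\rho_{j+1}\ \ (-1\le j\le3),\qquad |c_j|\le\theta^3\eta^j\ \ (j\ge4).
\end{gather*}

\begin{proposition}[One step of the cascade]\label{step}
For every sufficiently small $\theta$ there are $\tau,C>0$ with the following property. Let $\bx$ solve~\eqref{R} on $[0,t^*]$ up to errors bounded by $\theta^{10}\min(\lambda^j,\eta^j)$, with $\sup_{j,t}\eta^{-j_+}|\bx_j(t)|<\infty$. Suppose that $\bx(0)\in\mathcal S$ and that $|z_2|\le L^{-2}$ on $[0,t^*]$. Then
\[
t^*<\tau,\qquad |\bx_j|\le C\eta^{j_+},\qquad |z_0|+|z_1|\ge1/C .
\]
If $|z_2(t^*)|=L^{-2}$, then $t^*\ge1$ and $(\bx_{j+1}(t^*))_{j\in\Z}\in\mathcal S$.
\end{proposition}

\begin{proof}
In this proof constants do not depend on $\theta$, and $o(1)$ refers to $\theta\to0$. Let $E=N_0(0)$. Take $\tau=AL\theta^{-2}$, where $A$ is the maximum of $5/(\lambda_*MG_*(E,0)E^{p-1})$ on $[E_-,E_+]$. By continuity we may assume that $t^*\le\tau$ and
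\begin{equation}\label{boot}
\begin{gathered}
L^{-5}\le N_0,N_1\le3E_+,\qquad |z_3|\le\theta^{3/2},\qquad |c_j|\le L^2\theta\rho_{j+1}\ \ (-1\le j\le3),\\
|z_j|\le\theta^{5/2}\eta^{j-1},\ \ |c_j|\le\theta^3\eta^{j-1}\ \ (j\ge4),\qquad N_{j+1}\le3B\ell,\ \ |c_j|\le2\theta\ell^q\ \ (j\le-2),
\end{gathered}
\end{equation}
provided that we improve all these bounds.

\emph{Step 1: distant modes.} We have $|Z_3|\le C\theta^{3/2}$ and $|Z_j|\le C\theta^{5/2}\eta^j$ for $j\ge4$. Since $\lambda\eta^p<\eta$ and $\theta^{3p/2}\tau=o(\theta^{5/2})$, Duhamel's formula gives
\[
|z_j|\le(1+o(1))\theta^{5/2}\eta^j\ \ (j\ge5),\qquad |c_j|\le(1+o(1))\theta^3\eta^j\ \ (j\ge4).
\]
For $j\le0$ and $J_j=J(Z_j)$, identities~\eqref{MR} give
\begin{equation}\label{law}
\mu\dot N_j=\lambda^j\big(hJ_{j-1}-MJ_j+O(\theta^3)\big),\qquad \omega_c\tfrac d{dt}|c_j|^2=\lambda^j\big(-|c_j|^2+J_j+O(\theta^{10}|c_j|)\big).
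\end{equation}
For $j\le-2$ we have $|J_j|\le C\theta\ell^{q+1/2}|c_j|\le C\theta^2\ell^{p-1/2}$. So the bound $|c_j|\le\theta\ell^q$ persists. As $L=\ell^{2-p}$, the number $N_j$ changes by $O(\lambda^j\ell^{3/2})$. This is less than the margin $B\ell\lambda^j(\lambda-1)$ created by the shift of indices.

\emph{Step 2: the damped modes are slaved.} By~\eqref{taylor} and~\eqref{boot}, $\dot z_j=-i\lambda^j\varpi(N_j)z_j+O(\theta\rho_j)$ for $0\le j\le4$. The same holds for $j=-1$ with error $O(\theta)$. For $-1\le j\le3$, the product $P_j=\Phi(z_j)\bar z_{j+1}$ therefore satisfies
\[
\dot P_j=-i\lambda^j\big(M\varpi(N_j)-\lambda\varpi(N_{j+1})\big)P_j+O(\theta\rho_{j+1}).
\]
Put $\hat c_j=c_j-\theta\Gamma P_j/(\Lambda(N_j,N_{j+1})+i)$. The expansion of $F_c$ gives
\[
\tfrac d{dt}|\hat c_j|\le-\tfrac{\lambda^j}{2\omega_c}|\hat c_j|+CL^4\theta^2\rho_{j+1}.
\]
Since $|\dot\rho_{j+1}|\le C\theta\rho_{j+1}$, it follows that $|\hat c_j|\le C\theta\rho_{j+1}(L^4\theta+Le^{-t/C})$. Thus $|c_j|\le CL\theta\rho_{j+1}$, and $|c_j|\le C\theta\rho_{j+1}$ for $t\ge L$.

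Pass to the time $s=\theta^2t\le AL$, with derivative denoted by a prime. Let $\epsilon$ denote any function of the form $L^C(\theta+e^{-s/(C\theta^2)})$, so that $\int_0^{AL}\epsilon\le L^C\theta$. With $G_j=G(N_j,N_{j+1})$ we have obtained
\begin{equation}\label{flux}
\theta^{-2}J_j=G_jN_j^{p-1}N_{j+1}+O(\epsilon)\qquad(-1\le j\le3).
\end{equation}
Substituting the formula for $c_{j-1}$ into $F_b$, we also get, for $0\le j\le4$,
\begin{equation}\label{Z}
\begin{gathered}
z_j'=\big(-i\theta^{-2}\lambda^j\varpi(N_j)+\chi_j\big)z_j+\kappa_j\Psi(z_{j-2})+O(\epsilon\rho_j),\\
|\chi_j|\le C,\qquad 2\Re\chi_j=\lambda^jhG_{j-1}N_{j-1}^{p-1}+O(\rho_{j+1}^2).
\end{gathered}
\end{equation}
Here $\kappa_j=\lambda^jh^2\Gamma'\sigma/(2i\mu\theta^2)$ has modulus comparable to $\theta$.

\emph{Step 3: the transfer from $z_0$ to $z_1$.} By~\eqref{law} and~\eqref{flux}, $N_{-1}$ increases by at most $C\ell^{3/2}$, which is again within the margin. Together with~\eqref{Z}, these formulas also give
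\begin{equation}\label{LV}
N_0'=-MG_0N_0^{p-1}N_1+O(\ell^{p-1}N_0+\epsilon),\qquad N_1'=\lambda hG_0N_0^{p-1}N_1+O(N_1N_2+\epsilon).
\end{equation}
Here $G_0\asymp1$ and $\int N_2\le AL^{-3}$. Hence $N_1+wN_0=wE+O(\ell)$. So $N_1$ grows exponentially, reaches $E/2$ at a time $s_1\asymp\log L$ (if the interval lasts that long), and then stays above $E/3$. Moreover
\[
(N_0^{2-p})'=(p-2)MG_0N_1+O(\ell^{p-1}N_0^{2-p}+\epsilon),
\]
and $\ell^{p-1}L=\ell\to0$. Thus $N_0^{2-p}\asymp1+(s-s_1)_+$. In particular $N_0\ge\ell/C\gg N_*$, and the bounds on $N_0,N_1$ in~\eqref{boot} are improved. Also $\int N_0=o(L)$, and $(N_0,N_1)\to(0,E)$ as $s-s_1\to\infty$. Therefore
\begin{equation}\label{left}
N_1+wN_0=wE+o(\ell),\qquad N_0^{2-p}(s)=(1+o(1))(p-2)MG_*(0,E)Es\quad\text{if }s\asymp L .
\end{equation}

\emph{Step 4: the seeds.} Let $j\in\{0,1,2\}$ and consider~\eqref{Z} for $z_{j+2}$, as long as $|z_{j+2}|\le\theta^{1/2}$. Write the error as $O(\epsilon)z_{j+2}+O(\epsilon\theta^2)$. Variation of constants gives
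\begin{equation}\label{seed}
|z_{j+2}(s)|=(1+o(1))\,e^{\int_0^s\Re\chi_{j+2}}\,\big|z_{j+2}(0)+\kappa_{j+2}\mathcal I_j(s)+O(L^C\theta^3)\big|,
\end{equation}
where
\[
\mathcal I_j(s)=\int_0^sA_j\,e^{-i\theta^{-2}\int\Delta_j},\qquad
\Delta_j=\lambda^j\big(m\varpi(N_j)-\lambda^2\varpi(N_{j+2})\big)=\tfrac12\lambda^jmX(N_j^q-N_*^q)+O(\theta).
\]
The amplitude satisfies $|A_j|=(1+o(1))N_j^{p/2}e^{-\int\Re\chi_{j+2}}\le C$. By~\eqref{Z}, $|A_j'|+|\Delta_j'|\le C+\epsilon$. For $j=1,2$ the exponential factor in~\eqref{seed} is $1+o(1)$.

For $j=0$ and $j=2$ we have $|\Delta_j|\ge L^{-C}$, because $N_2\ll N_*\ll N_0$. Integration by parts gives $\mathcal I_j=O(L^C\theta^2)$. Thus $|z_4|\le(1+o(1))\theta^{5/2}\eta^4$ and
\begin{equation}\label{z2}
|z_2(s)|=(1+o(1))|z_2(0)|\exp\Big(\tfrac12\lambda^2h\int_0^sG_1N_1^{p-1}\Big).
\end{equation}
Formula~\eqref{z2} persists after $|z_2|$ has reached $\theta^{1/2}$, since the forcing then contributes $O(\theta^{1/2})$ to $(\log|z_2|)'$.

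For $j=1$ there is one stationary point. Indeed, \eqref{z2} gives $N_2\le\theta$ for $s\le s_1$. So on $[1,s_1]$ the derivative $N_1'$ equals the positive Lipschitz function $\lambda hG_0N_0^{p-1}N_1$ up to $O(L^C\theta)$. Hence $\Delta_1$ has a single zero $s_*\asymp\log L$, at which $N_1\sim N_*$. We have $|\Delta_1|\ge L^{-C}\min(1,|s-s_*|)$ and
\[
\Delta_1'=\nu+O\big(L^C(|s-s_*|+\theta)\big)\quad\text{for }|s-s_*|\le1,\qquad\nu\asymp N_*^q .
\]
Integrate by parts on $|s-s_*|>\theta^{4/5}$. On the remaining interval replace $A_1$ by $A_1(s_*)$ and the phase by its quadratic approximation. Both operations cost $O(L^C\theta^{6/5})$, and a Fresnel integral remains. Thus $\mathcal I_1=O(\theta^{4/5})$ at all times, also when the interval ends before $s_*$. This improves the bound on $z_3$. For $s\ge s_*+1$ we get $|\mathcal I_1|\asymp\theta N_*^{(p-q)/2}$, and so
\begin{equation}\label{z3}
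|z_3(s)|\asymp\theta^2L^{-(p+1)/2}.
\end{equation}

\emph{Step 5: the return.} By~\eqref{z2} and Step 3, $|z_2|$ reaches $L^{-2}$ at a time
\[
S=(1+o(1))\frac{4L}{\lambda_*MG_*(E,0)E^{p-1}}<AL .
\]
This closes the continuity argument. At that time~\eqref{left} gives $N_0=E\ell(\Theta(E)+o(1))\le B\ell$. By~\eqref{w},
\[
N_1(S)=E\big(1+\ell\,(\Theta_0-\Theta(E)+o(1))\big).
\]
The correction is small, positive near $E_-$ and negative near $E_+$. Hence $N_1(S)\in[E_-,E_+]$. The other conditions defining $\mathcal S$ follow from Steps 1--4 and~\eqref{z3}.
\end{proof}

From now on $\theta$, and hence $\beta$, are fixed.

\section{Construction of the domain}\label{s4}

\subsection{A self-similar network of cavities}

Let $\Pi=\{H/r<x_3<H\}$ and $\Pi_n=k_n^{-1}\Pi$. The reservoir is a finite row of rings
\[
B_i=\Pi\cap\{\varrho_1+(i-1)l<\varrho<\varrho_1+il\},\qquad V_0=\tfrac1{4\varrho^2}+\omega_c^2-\pi^2/l^2+W\ \text{ on }B_i .
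\]
The ground state $\phi_i$ of $B_i$ has eigenvalue $\omega_c^2$, and $\|\phi_i\|_{L^\infty}\le Cl^{-1/2}$. We take $l$ large and outside a countable set, so that no other eigenvalue of $B_i$ is in $\Q(r)$. Let $Y=D\cup\bigcup B_i$ and $Y_n=k_n^{-1}Y$. The components of the $Y_n$ are the \emph{cavities}, and $\Sigma$ is the union of their boundaries.

We shall choose a bounded function $V_1$ on $Y$ and a smooth transparency $\mathfrak b\ge0$. The latter is compactly supported in the interiors of the faces shared by $D$ and $r^{-1}D$, by $D$ and $B_1$, and by consecutive $B_i$. Extend these functions by
\[
V_0(x/r)=r^2V_0(x),\qquad V_1(x/r)=r^{1+\gamma}V_1(x),\qquad \mathfrak b(x/r)=r^{\gamma-2}\mathfrak b(x).
\]
A \emph{mode} of frequency $\omega$ is a normalized separated Dirichlet eigenfunction of $-\Delta+V_0$ in one cavity, with eigenvalue $\omega^2$. For two modes of the same frequency put
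\[
\mathcal B(\varphi,\varphi')=\int V_1\varphi\varphi'-\int_\Sigma\mathfrak b\,\partial_\nu\varphi\,\partial_\nu\varphi',
\]
where each normal derivative points into the cavity of the mode. By Lemma~\ref{cavity}(ii), $V_1$ lets us prescribe $\mathcal B(\varphi,\varphi)$ freely for the \emph{main modes} $\varphi_a,\dots,\varphi_d,\phi_i$. By the same lemma, $\mathcal B$ couples the other modes of $Y$ only among themselves. Up to scaling, the main modes form two blocks. We tune them in terms of a large parameter $K$.

\emph{First block.} It consists of $\varphi_a$, $r^{-3/2}\varphi_b(\cdot/r)$ and $r^{-3}\varphi_d(\cdot/r^2)$, all of frequency $1$. Between $D$ and $r^{-1}D$ take $\mathfrak b=K\mathfrak b_0$. Here $\mathfrak b_0$ is a fixed bump on whose support the relevant normal derivatives do not vanish. Choose the signs of $\varphi_b,\varphi_d$ so that both off-diagonal entries are negative. Choose the diagonal so that the matrix of $\mathcal B$ is
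\[
K\mathsf J-\mathsf d\,\mathrm{Id},\qquad \mathsf Jv=0,\qquad v=(1,g^{1/2}\theta,g\sigma),\qquad |v|^2=\mu .
\]
The Jacobi matrix $\mathsf J$ does not depend on $K$ and has eigenvalues $0<\nu_1<\nu_2$. As $\sigma\to0$ only its last diagonal entry is unbounded, so $\nu_1/\nu_2\to0$. This ratio is therefore a non-constant analytic function of $\sigma$. We fix $\sigma\in[\theta^3,2\theta^3]$ with $\nu_1/\nu_2\notin\Q(\lambda)$. Since $\lambda$ is transcendental,
\begin{equation}\label{indep}
\text{the numbers }\lambda^i\nu_1,\ \lambda^i\nu_2\ (i\in\Z)\text{ are rationally independent.}
\end{equation}

\emph{Second block.} On $\varphi_c,\phi_1,\phi_2,\dots$ the matrix of $\mathcal B$ can be made equal to $\left(\begin{smallmatrix}\mathsf d_c&\mathsf e^T\\ \mathsf e&\mathsf C\end{smallmatrix}\right)$, where $\mathsf C$ is any Jacobi matrix and $\mathsf e$ is any nonzero multiple of the first basis vector. Every finitely supported positive measure is the spectral measure of such a pair $(\mathsf C,\mathsf e)$. Approximating a Cauchy density, we choose the number of rings, $\mathsf C$ and $\mathsf e$ so that
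\begin{equation}\label{kernel}
\big|\mathsf e\cdot e^{-is\mathsf C/(2\omega_c)}\mathsf e-2\omega_cKe^{-K|s|}\big|\le K^{-5}\qquad(|s|\le K^4).
\end{equation}
Finally we require $l\ge K$.

\subsection{Realization by a Dirichlet domain}

Let $\Pi^*=\{H/r^2<x_3<rH\}$.

\begin{proposition}\label{dom}
For every large $K$ there is a bounded Sobolev admissible domain $\Omega\subset\{0<x_3<H,\ \varrho>\varrho_0x_3/(2H)\}$, smooth away from $0$, with the following properties. Let $u\in H_0^1(\Omega)$ and $U=u(\cdot/k_n)$. The terms $o(\cdot)$ refer to $n\to\infty$ and are uniform in $u$.
\begin{enumerate}
\item[(i)] $\|u/x_3\|\le\frac12\|\nabla u\|$.
\item[(ii)] $\|U\|_{L^2(\Pi\setminus Y)}+\|U\|_{L^2(\partial Y)}\le o(1)\|U\|_{H^1(\Pi^*)}$.
\item[(iii)] For each mode $\varphi$ of $Y$, of frequency $\omega$, there are $\varphi^{(n)}\in H^1_0(k_n\Omega)$, supported in $\Pi^*$ and tending to $\varphi$ in $L^2$, such that
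\[
\Big|\int\nabla U\cdot\nabla\varphi^{(n)}-\omega^2\int U\varphi^{(n)}-\eps_n\int U\varphi^\sharp\Big|\le o(\eps_n)\|U\|_{H^1(\Pi^*)} .
\]
Here $\varphi^\sharp\in L^2(rD\cup Y\cup r^{-1}D)$ satisfies $\int\varphi^\sharp\varphi'=\mathcal B(\varphi,\varphi')$ for all modes $\varphi'$ of frequency $\omega$.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{appB}. We record a consequence of (i). For $u\in\mathcal D(-\Delta)$ and $\phi=(x_3+\epsilon)^{-1}$ we have $\|\nabla(\phi u)\|^2=-\int\phi^2u\Delta u+\|\phi^2u\|^2$ and $\|\phi^2u\|\le\frac12\|\nabla(\phi u)\|$. Letting $\epsilon\to0$ gives $\|u/x_3^2\|+\|\nabla u/x_3\|\le C\|\Delta u\|$. Hence
\begin{equation}\label{hardy}
\|u[t]\|_{1,j}:=\Big(\int_{\Pi_j}|\nabla u|^2+|\partial_tu|^2+\frac{u^2}{x_3^2}\Big)^{1/2}\le C\min\big(\|u[t]\|_1,\ k_j^{-1}\|u[t]\|_2\big),
\end{equation}
with $C$ independent of $K$.

\section{Approximation of the wave equation by the reduced system}\label{s5}

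\subsection{Amplitudes and a priori estimates}

For a strong solution in $\Omega$ put $U_j(t,y)=k_j^{-\beta}u(t,y/k_j)$. Then
\begin{equation}\label{resc}
k_j^{-2}\partial_t^2U_j-\Delta U_j+\eps_jf(U_j)=0,\qquad k_j\eps_j=\lambda^j .
\end{equation}
The amplitude at level $j$ of a mode $\varphi$ of $Y$, of frequency $\omega$, is
\[
\zeta_{j,\varphi}(t)=\frac12e^{i\omega k_jt}\int\Big(U_j+\frac i{\omega k_j}\partial_tU_j\Big)\varphi .
\]
Denote the amplitudes of $\varphi_a,\dots,\varphi_d$ by $a_j,\dots,d_j$, and the vector of amplitudes of the $\phi_i$ by $\psi_j$. Set
\[
\xi_j=(a_j,\ g^{1/2}b_{j-1},\ g\,d_{j-2}),\qquad z_j=\xi_j\cdot v/\mu,\qquad \bx_j=(z_j,c_j).
\]

Let $\bx^0\in\mathcal S$ have $z_0^0=i\sqrt{E_-}$, $z^0_1=iL^{-2}$, $z^0_2=i\theta^2$, and all other entries zero. Given a large $n_0$, define $\zeta^0$ by $\xi_j=z^0_{j-n_0}v$, all other amplitudes being zero. Consider the finite sum
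\[
\mathsf u_{n_0}=\sum_{j,\varphi}2\omega k_j^{1+\beta}\,\Im\zeta^0_{j,\varphi}\;\varphi^{(j)}(k_j\,\cdot),
\]
and let $\mathcal O_{n_0}$ be the open $\|\cdot\|_2$-ball of radius $1/k_{n_0}$ about $(0,\mathsf u_{n_0})$. By density it contains data $(0,u_1)$ with $u_1\in C_c^\infty(\Omega)$. Proposition~\ref{dom}(iii) with $U=\varphi^{(n)}$ shows that $\|\nabla\varphi^{(n)}\|\to\omega$. So, for $n_0$ large depending on $K$, data in $\mathcal O_{n_0}$ have energy at most $Ck_{n_0}^{-2\alpha}$ and satisfy $\|u[0]\|_2\le Ck_{n_0}^{1-\alpha}$. We consider only such data.

Let $P=3(p-1)/\gamma$ and $\|U\|_*=\|U\|_{L^{2p}(\Pi)}+\|U\|_{L^P(\Pi)}$. Fix $C_0$ with $\|U_Z\|_*\le C_0|Z|$. The constant $C_1$ below will be fixed in Section~\ref{s6}, independently of $K$.

\begin{definition}
The solution is \emph{controlled} on $[0,t^*]$, $t^*<T$, if this interval is divided into finitely many consecutive closed intervals $I_{n_0},I_{n_0+1},\dots$ such that
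\[
|I_n|\le2\tau\lambda^{-n},\qquad \|U_j(t)\|_*\le2C_1\eta^{(j-n)_+}\quad(t\in I_n,\ j\in\Z).
\]
\end{definition}

\begin{lemma}\label{apriori}
A controlled solution satisfies, for $t\in I_n$ and with $C$ independent of $K$, $n_0$ and $t^*$,
\[
\|u[t]\|_2\le Ck_n^{1-\alpha},\qquad \|U_j\|_{H^1(\Pi)}+k_j^{-1}\|\partial_tU_j\|_{L^2(\Pi)}\le C\min\big(\eta_1^{(j-n)_+},\,r^{\alpha(j-n_0)}\big).
\]
\end{lemma}

\begin{proof}
Only the layers $j\ge0$ meet $\Omega$. Let $A_1=\sup_{j,t}k_j^\alpha\|u[t]\|_{1,j}$ and $A_2=\sup_n\sup_{I_n}k_n^{\alpha-1}\|u[t]\|_2$. Both are finite. Put $A=A_1^{1-\gamma}A_2^\gamma$. By the H\"older and Sobolev inequalities,
\[
\|f'(u)\partial_tu\|_{L^2(\Pi_j)}\le C\|u\|_{L^P(\Pi_j)}^{p-1}\|\partial_tu\|_{L^2(\Pi_j)}^{1-\gamma}\|\nabla\partial_tu\|^\gamma .
\]
Scaling then gives, on $I_n$,
\begin{align}
\|f(u)\|_{L^2(\Pi_j)}&\le C\lambda^jk_j^{-\alpha}\eta^{p(j-n)_+},\label{f0}\\
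\|\partial_tf(u)\|_{L^2(\Pi_j)}&\le CA\lambda^nk_j^{1-\alpha}(k_j/k_n)^{\gamma\alpha}\eta^{(p-1)(j-n)_+}.\label{f1}
\end{align}
A solution of $\partial_t^2y-\Delta y=F$ obeys $\|y[t]\|_2\le\|y[0]\|_2+\|F(0)\|+\|F(t)\|+\int_0^t\|\partial_tF\|$. Summing~\eqref{f0} and~\eqref{f1} with the help of~\eqref{eta}, we find $A_2\le C+CA$. Hence $A_2+A\le C(1+A_1)$.

For $i\ge n_0$ write $u=y+\tilde y$. Here $y$ has the data of $u$ and the source $-f(u)$ restricted to the layers $j<i$. Summing first in $n$ and then in $j$ gives, at all times,
\[
\|y[t]\|_2\le C(1+A_1)k_i^{1-\alpha},\qquad \|\tilde y[t]\|_1\le Ck_i^{-\alpha}.
\]
For $i<n_0$ the same holds with $y=0$, by conservation of energy. Now~\eqref{hardy} gives
\[
k_j^\alpha\|u[t]\|_{1,j}\le C(1+A_1)r^{-(1-\alpha)(j-i)}+Cr^{\alpha(j-i)} .
\]
Taking $j-i$ to be a large constant yields $A_1\le C$, and then $A_2\le C$. The remaining bounds follow from~\eqref{hardy} and conservation of energy.
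\end{proof}

\subsection{Convergence of the amplitudes}

Define
\[
\tilde\bx_j(t)=e^{\lambda^jt\mathsf L}\bx^0_{j-n_0}+\lambda^j\int_0^te^{\lambda^j(t-t')\mathsf L}\mathcal N_j(\bx(t'))\,dt',\qquad
\mathcal E_j=|\bx_j-\tilde\bx_j|+\big(\|U_j\|_*-C_0|Z_j|\big)_+ ,
\]
where $Z_j$ is formed from $\bx$ as in Section~\ref{s3}.

\begin{proposition}\label{reduce}
For every $\delta>0$ there is $K$ such that, for all large $n_0$, every controlled solution satisfies $\mathcal E_j(t)\le\delta\eta^{(j-n)_+}$ for $t\in I_n$ and $j\in\Z$.
\end{proposition}

\begin{proof}
By Lemma~\ref{apriori} and~\eqref{eta}, $\mathcal E_j\le C\eta_1^{(j-n)_+}$ with $C$ independent of $K$. Let $\mathfrak e(K)$ be the upper limit, as $n_0\to\infty$, of the supremum of $\mathcal E_j(t)$ over all $j$, $t$ and controlled solutions. Since $\eta_1<\eta$, it suffices to show that $\mathfrak e(K)\to0$ as $K\to\infty$.

We use the following averaging fact twice. Let $\mathcal G(y,\cdot)$ be quasi-periodic with fixed frequencies and depend continuously on $y$. If $y_k\to y$ locally uniformly and $R_k\to\infty$, then $\mathcal G(y_k(s),R_ks+\tau_k)$ tends weakly to the mean of $\mathcal G(y(s),\cdot)$, for any shifts $\tau_k$. This follows by approximating $y$ by step functions.

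\emph{Step 1: the limit $n_0\to\infty$.} Fix $K$, and take a sequence of solutions, levels $j$ and times $t$ realizing $\mathfrak e(K)$. If $j-n_0\to-\infty$, then $\mathcal E_j\to0$ by Lemma~\ref{apriori}. So we may assume that $j\to\infty$ and $\lambda^jt\to s_0\in[0,\infty]$. Use the time $s=\lambda^j(t'-t)\le0$ and relabel the level $j+i$ as $i$. If $t'\in I_n$, then $|s|\le C\lambda^{j-n}$. As $\eta_1=\lambda^{-\varkappa}$, the local norms of Lemma~\ref{apriori} at level $i$ are at most
\begin{equation}\label{decay}
C_i(1+|s|)^{-\varkappa},\qquad C_i\text{ independent of }K .
\end{equation}

Replace $\varphi$ by $\varphi^{(j+i)}$ in the definition of the amplitude. This changes it by $o(1)$. By~\eqref{resc} and Proposition~\ref{dom}(iii), the modified amplitude satisfies
\[
2\mathrm i\omega\,\partial_s\zeta_{i,\varphi}=\lambda^ie^{\mathrm i\omega k_{j+i}t'}\Big(\int U_i\varphi^\sharp+\int f(U_i)\varphi+o(1)\Big),
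\]
where in this proof $\mathrm i$ is the imaginary unit. So along a subsequence all amplitudes converge locally uniformly. We keep the same notation for the limits.

By Proposition~\ref{dom}(ii), weak limits of $U_i$ on $\Pi$ belong to $H^1_0(Y)$. Hence the norm $|\!|\!|\zeta_i|\!|\!|=(\sum_\varphi\omega^2|\zeta_{i,\varphi}|^2)^{1/2}$ of the limit obeys~\eqref{decay}. By Rellich's theorem, finitely many modes approximate $U_i$ in $\|\cdot\|_*$ to any given accuracy, uniformly in $s$, far enough along the sequence. We may therefore average, and obtain
\[
2\mathrm i\omega\,\partial_s\zeta_{i,\varphi}=\lambda^i\big((\mathcal B\zeta)_{i,\varphi}+F_\varphi(\zeta_i)\big).
\]
Here $\mathcal B$ acts on the normalized coefficients of modes of equal frequency. The term $F_\varphi(\zeta)$ is the mean over $\tau'\in\R$ of $e^{\mathrm i\omega\tau'}\int f\big(\sum_{\varphi'}2\Re(\zeta_{\varphi'}e^{-\mathrm i\omega'\tau'})\varphi'\big)\varphi$. If $s_0<\infty$, the values at $-s_0$ are zero or a shift of $\zeta^0$.

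\emph{Step 2: only the main modes are excited.} Split $\zeta_i=\zeta_i^{\rm main}+\zeta_i^{\rm rest}$. If $\varphi$ is not a main mode, its frequency is not in $\Q(r)$, so $F_\varphi(\zeta_i^{\rm main})=0$. Bessel's inequality and the embedding $H^1_0(Y)\subset L^{2p}$ give
\[
\Big(\sum_{\varphi\text{ not main}}|F_\varphi(\zeta_i)|^2\Big)^{1/2}\le C|\!|\!|\zeta_i|\!|\!|^{p-1}|\!|\!|\zeta_i^{\rm rest}|\!|\!| .
\]
On these modes $\mathcal B$ acts by finite symmetric blocks, each within one level and one frequency. Therefore $\partial_s|\!|\!|\zeta_i^{\rm rest}|\!|\!|^2\le C|\!|\!|\zeta_i|\!|\!|^{p-1}|\!|\!|\zeta_i^{\rm rest}|\!|\!|^2$. The coefficient is integrable, since $(p-1)\varkappa>1$, and $\zeta_i^{\rm rest}\to0$ as $s\to-s_0$. Thus $\zeta_i^{\rm rest}=0$.

As $r$ is irrational, the remaining means are the torus means of Section~\ref{s2}. Writing $F^i=F(a_i,b_i,c_i,d_i)$, we are left with
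\begin{align}
2\mathrm i\,\partial_s\xi_i&=\lambda^i\big((K\mathsf J-\mathsf d)\xi_i+(F_a^i,\ hg^{-1/2}F_b^{i-1},\ h^2g^{-1}F_d^{i-2})\big),\label{xi}\\
2\mathrm i\omega_c\partial_sc_i&=\lambda^i(\mathsf d_cc_i+F_c^i+\mathsf e\cdot\psi_i),\qquad
2\mathrm i\omega_c\partial_s\psi_i=\lambda^i\big(\mathsf C\psi_i+c_i\mathsf e+O(l^{-q}|\psi_i|^p)\big).\label{bath}
\end{align}
By~\eqref{decay}, the integral defining $\tilde\bx_j$ passes to the limit. Consequently $\mathfrak e(K)$ is bounded by the defect, at $i=0$ and $s=0$, in Duhamel's formula for~\eqref{R} started at $-s_0$, plus
\begin{equation}\label{rem}
C\sum_{i=0}^2|\xi_i(0)-z_i(0)v|+Cl^{-1/3}|\psi_0(0)| .
\end{equation}

\emph{Step 3: the limit $K\to\infty$.} We pass to subsequences freely, and assume that $s_0$ converges in $[0,\infty]$. Solve the equation for $\psi_i$ from the time $s_1=\max(-s_0,-K^2)$. Since $|\mathsf e|\le CK^{1/2}$, the initial value and the nonlinear term contribute $O(K^{1/2-2\varkappa}+K^{1/2-q})$ to $\mathsf e\cdot\psi_i$. By~\eqref{kernel},
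\[
\mathsf e\cdot\psi_i(s)=-\mathrm i\int_{s_1}^s\lambda^iKe^{-\lambda^iK(s-s')}c_i(s')\,ds'+o(1).
\]
This is bounded. So the $c_i$ are equi-Lipschitz and converge, and $\mathsf e\cdot\psi_i\to-\mathrm ic_i$ for $s>-s_0$.

Let $v_1,v_2$ be unit eigenvectors of $\mathsf J$ for $\nu_1,\nu_2$, and write
\[
\xi_i=z_iv+\sum_{k=1,2}y_{i,k}\,e^{-\mathrm iK\lambda^i\nu_ks/2}v_k .
\]
By~\eqref{xi}, the $z_i$ and $y_{i,k}$ are equi-Lipschitz. With $\mathcal H^i=\mathcal H(a_i,b_i,c_i,d_i)$,
\[
2\mathrm i\,\partial_sy_{i,k}=\lambda^i\Big(-\mathsf dy_{i,k}+\frac{\partial}{\partial\bar y_{i,k}}\big(\mathcal H^i+h\mathcal H^{i-1}+h^2\mathcal H^{i-2}\big)\Big).
\]
By~\eqref{indep}, averaging makes each $\mathcal H^i$ invariant under separate rotations of all the $y_{i,k}$. So $|y_{i,k}|$ is constant in the limit. It vanishes as $s\to-s_0$, hence identically. Thus $\xi_i\to z_iv$, that is, $(a_i,b_i,c_i,d_i)\to Z_i$.

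The scalar product of~\eqref{xi} with $v$, together with~\eqref{bath}, now shows that the limit solves~\eqref{R} exactly. By~\eqref{decay} and dominated convergence, the Duhamel defect tends to zero. So does~\eqref{rem}.
\end{proof}

\section{Finite time blow-up}\label{s6}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $C$ be the constant of Proposition~\ref{step}. Choose $C_1$ so that the bounds $|\bx_j|\le(C+1)\eta^{j_+}$ imply $C_0|Z_j|\le(C_1-1)\eta^{j_+}$.

Suppose that a solution is controlled and satisfies the conclusion of Proposition~\ref{reduce}. On $I_n$ the sequence $\tilde\bx$ then solves~\eqref{R} up to the errors
\[
C'\lambda^j|\mathcal N_j(\bx)-\mathcal N_j(\tilde\bx)|\le C''\delta\lambda^j\eta^{p(j-n)_+}\le C''\delta\lambda^n\min(\lambda^{j-n},\eta^{j-n}).
\]
By Lemma~\ref{apriori}, $C''$ does not depend on $K$ or $\delta$. Fix $\delta\le\min(1,1/(4C))$ with $C''\delta\le\theta^{10}$. Proposition~\ref{reduce} now fixes $K$, and hence $\Omega$.

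Take $n_0$ large and data in $\mathcal O_{n_0}$. Put $t_{n_0}=0$. Let $t_{n+1}$ be the first time after $t_n$ at which $|\tilde z_{n+2}|=L^{-2}$, or $T$ if there is none. We claim that the intervals $I_n=[t_n,t_{n+1}]\cap[0,t^*]$ make the solution controlled for every $t^*<T$.

This holds for small $t^*$, because by~\eqref{hardy} the norm $\sup_j\eta^{-(j-n)_+}\|U_j(t)\|_*$ is continuous in $t$ for each $n$. Suppose it holds for some $t^*$. Apply Proposition~\ref{step} successively to $\big(\tilde\bx_{n+j}(t_n+\lambda^{-n}t)\big)_j$ for $n=n_0,n_0+1,\dots$. Together with Proposition~\ref{reduce}, it gives on $I_n$
\begin{equation}\label{improved}
|I_n|\le\tau\lambda^{-n},\qquad \|U_j\|_*\le C_1\eta^{(j-n)_+},\qquad |z_n|+|z_{n+1}|\ge1/(2C).
\end{equation}
By~\eqref{hardy} and Lemma~\ref{apriori}, the last bound implies
\begin{equation}\label{size}
\|u[t]\|_2\asymp k_n^{1-\alpha}\quad\text{on }I_n .
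\end{equation}
So the $t_n$ cannot accumulate before $T$. The first two bounds in~\eqref{improved} improve the control by a factor of two. The claim follows by continuity.

Therefore $T\le\tau\sum_{n\ge n_0}\lambda^{-n}<\infty$, and both $\|u(t)\|_{L^\infty}$ and $\|u[t]\|_2$ are unbounded. By~\eqref{size}, all the $t_n$ are less than $T$. Proposition~\ref{step} gives $t_{n+1}-t_n\asymp\lambda^{-n}$, so $T-t\asymp\lambda^{-n}$ on $[t_n,t_{n+1}]$. With~\eqref{size} this proves~\eqref{rate}. Both $T$ and the energy tend to zero as $n_0\to\infty$.
\end{proof}

\begin{remark}
A strong damping $-\nu\Delta\partial_tu$, as in~\cite{DRT}, excludes this blow-up on every domain. Multiplying the damped equation by $-\Delta u$ gives the known identity (cf.~\cite{KZ})
\[
\tfrac d{dt}\Big(\tfrac\nu2\|\Delta u\|^2-\int\partial_tu\,\Delta u\Big)+\|\Delta u\|^2+\int f'(u)|\nabla u|^2=\|\nabla\partial_tu\|^2,
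\]
whose right side is integrable in time by the energy identity. So $\|\Delta u\|$ stays bounded. Theorem~\ref{main} shows that for $p>3$ such independence of the geometry is lost when $\nu=0$.
\end{remark}

\begin{remark}
The domain depends on $p$. It is a $W^{1,s}$-extension domain for all $s\in[1,\infty)$, but it is finely perforated and is not a uniform domain. We make no claim about uniform domains, or about perturbations of the data which break the axial symmetry.
\end{remark}

\appendix

\section{Proof of Lemma~\ref{cavity}}\label{appA}

Multiplication by $\varrho^{1/2}$ turns $-\Delta+V_0$ into $(-\partial_\varrho^2+Q)+(-\partial_3^2+W)$. For large $H$, the constant $W=-\pi^2/(H-H/r)^2$ has first eigenvalue $0$, and the inequalities on $W$ and $H$ in (i) hold.

Choose $l_0$ with $\pi^2/l_0^2<\omega_0^2/4$ and $\pi^2/l_0^2\notin\Q(r)$. Take four disjoint closed intervals of length $l_0$ in $(0,9l_0)$, indexed by $i\in\{a,b,c,d\}$. Let $(\chi_i)$ be a smooth partition of unity with $\chi_i=1$ on the $i$-th interval. Let $\chi_0\ge0$ be smooth and vanish exactly on these intervals. On $[0,9l_0]$ put
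\[
Q=\sum_i(\omega_i^2-\pi^2/l_0^2+x_i)\chi_i+A\chi_0 .
\]
As $A\to\infty$, the ordered Dirichlet eigenvalues increase to the numbers $\omega_i^2+x_i+\pi^2(k^2-1)/l_0^2$, $k\ge1$. By Dini's theorem the convergence is uniform for $x$ in a small closed ball of $\R^4$. For large $A$, Brouwer's theorem gives $x$ such that all four $\omega_i^2$ are eigenvalues. Also $Q>\omega_0^2/2$.

Consider all smooth pairs $(Q,W)$ satisfying the strict inequalities and having these five eigenvalues, with the same indices. They form a Baire space. The gradient of a Dirichlet eigenvalue with respect to the potential is the square of its eigenfunction. On an interval these squares are linearly independent~\cite[Ch.~2]{PT}. By the implicit function theorem, a nontrivial rational combination of the other eigenvalues of the two operators takes a given value only on a closed nowhere dense set. So we can arrange that no such combination lies in $\Q(r)$.

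This gives (i) and (ii), except possibly for ratios among $\omega_a,\dots,\omega_d$ themselves. For these, comparison of the coefficients of $r$ shows that $\omega=r\omega'$ only in the two listed cases.

Finally translate $[0,9l_0]$ to $[\varrho_0,\varrho_1]$, which does not change the spectrum. Each of $\Gamma$, $\Gamma'$ and $X_c-\omega_c(M+\lambda_*)X$ has the form $\int_0^{9l_0}(\varrho_0+x)^{-q}R(x)\,dx$, with $R$ continuous, not identically zero and independent of $\varrho_0$. This function of $\varrho_0>0$ is analytic. It is not identically zero, since its expansion at infinity contains all moments of $R$. Choose $\varrho_0<9l_0/(r-1)$ outside the three discrete zero sets.\qed

\section{Proof of Proposition~\ref{dom}}\label{appB}

\emph{A measure.} In the half-plane $(\varrho,x_3)$ take a sector $\{\varrho_0x_3/(2H)<\varrho<Cx_3\}$ containing the closed sections of all $Y_n$. Let $\mathcal U$ be a convex open subset of it, contained in $\{x_3<1/4\}$, equal to the sector near $0$ and smooth elsewhere. Identify it with the corresponding solid of revolution. Let $V=V_0+V_1$ on $Y_n$ for $n\ge n_*$, and $V=x_3^{-4}$ elsewhere. For large $n_*$ these cavities lie in $\mathcal U$, and $V\ge16/x_3^2$ by Lemma~\ref{cavity}(i). Let $\mathfrak m$ be the sum of $V\,dx$ and the surface measure on their walls with density $(\mathfrak b+x_3^4)^{-1}$.

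In the variable $y=k_nx$, normalized like the Dirichlet integral, the densities of $\mathfrak m$ are
\begin{equation}\label{dens}
V_0+\eps_nV_1\ \text{ on cavities},\qquad (\eps_n\mathfrak b+k_n^{-3}y_3^4)^{-1}\ \text{ on walls},\qquad k_n^2y_3^{-4}\ \text{ elsewhere}.
\end{equation}

\emph{The holes.} We follow~\cite{CM,DM} and work in the half-plane, with the planar measure having the same densities. Cover $\mathcal U$ by disjoint half-open dyadic squares, finitely many in each layer. The mesh in each layer will be very small. In a square $S\subset\mathcal U$ of side $h_S$, remove the concentric closed disc of radius $R_S=\frac14h_Se^{-2\pi/\mathfrak m(S)}$. Let $\Omega$ be obtained by rotating what remains.

For $y\in H^1(S)$ let $\bar y_S$ be its mean on the concentric circle of radius $h_S/4$. Then
\begin{equation}\label{cell}
\int_S|y-\bar y_S|^2d\mathfrak m\le C_nh_S\int_S|\nabla y|^2,\qquad \mathfrak m(S)\,\bar y_S^2\le\int_S|\nabla y|^2\ \text{ if $y=0$ on the disc}.
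\end{equation}
Here $C_n$ depends only on the layer. The first bound follows from the Poincar\'e and trace inequalities. The second is the Cauchy--Schwarz inequality along radii.

If $S$ meets $\partial\mathcal U$, then by convexity $u$ vanishes on a fixed fraction of $3S$, so $\int_Su^2d\mathfrak m\le C_nh_S^2\int_{3S}|\nabla u|^2$. The weight $\varrho$ is almost constant on each square. For fine meshes we thus obtain $\int u^2d\mathfrak m\le4\int|\nabla u|^2$ in $\R^3$. The same inequality holds with a compact set on the left and the squares near it on the right. This gives (i) and, by~\eqref{dens}, also (ii).

\emph{The test functions.} Given a mode $\varphi$, let $\varphi_1$ be a smooth function equal to $\mathfrak b\,\partial_\nu\varphi$ on $\Sigma$ and supported near the windows of its cavity. Put
\[
\psi=\varphi+\eps_n\varphi_1,\qquad \varphi^\sharp=V_1\varphi+(-\Delta+V_0-\omega^2)\varphi_1 .
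\]
Green's formula in each cavity gives $\int\varphi^\sharp\varphi'=\mathcal B(\varphi,\varphi')$, and also
\[
\int\nabla U\cdot\nabla\psi+\int U\psi\,d\mathfrak m-\omega^2\int U\psi-\eps_n\int U\varphi^\sharp
=\eps_n^2\int V_1U\varphi_1-\int_\Sigma k_n^{-3}y_3^4\,U\partial_\nu\varphi\,d\mathfrak m .
\]
By the local bound for $\int U^2d\mathfrak m$, the right side is $O(\eps_n^2+k_n^{-3/2})\|U\|_{H^1(\Pi^*)}$.

Let $\mathsf w$ vanish on the discs, be harmonic in the planar annuli with radii $R_S$ and $h_S/4$, and equal $1$ elsewhere. Set $\varphi^{(n)}=\mathsf w\psi$. In the half-plane,
\[
\int\varrho\,\nabla U\cdot\nabla(\mathsf w\psi)=\int\varrho\,\mathsf w\nabla U\cdot\nabla\psi+\int\nabla\mathsf w\cdot\nabla(\varrho U\psi)-\int U\,\nabla\mathsf w\cdot\nabla(\varrho\psi).
\]
The middle term equals $\sum_S\mathfrak m(S)\overline{(\varrho U\psi)}_S$. By~\eqref{cell} it differs from $\int\varrho U\psi\,d\mathfrak m$ by at most $C_{n,\varphi}(\max h_S)^{1/2}\|U\|_{H^1(\Pi^*)}$. Moreover
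\[
\|1-\mathsf w\|_{L^2(S)}\le C\mathfrak m(S)h_S,\qquad \int_S|\nabla\mathsf w|^{3/2}\le C\mathfrak m(S)^{3/2}h_S^{1/2}.
\]
So $\mathsf w\to1$ in $L^2$ and $\nabla\mathsf w\to0$ in $L^{3/2}$ on the support of $\psi$ as the meshes shrink, while $\psi$ is Lipschitz and $U\in L^3$. Choose the meshes so that, at each level $n$, the resulting errors for the first $n$ modes are at most $\eps_n^2\|U\|_{H^1(\Pi^*)}$, and $\|(1-\mathsf w)\psi\|\le\eps_n^2$. This imposes finitely many conditions on each layer, and proves (iii).

\emph{Admissibility.} The boundary of $\Omega$ consists of $\partial\mathcal U$ and of smooth tori which accumulate only at $0$. The sum of their surface measures, with sufficiently small positive weights, is upper $2$-regular and has support $\partial\Omega$.

Fix a planar extension operator from $\{1<|x|<2\}$ to $\{|x|<2\}$ which is bounded on $L^s$ and $W^{1,s}$ and preserves constants. It bounds the $L^s$ norms of the function and of its gradient separately, so these bounds are invariant under dilation. Apply it around every hole, in every meridian half-plane. It commutes with the angular derivative, so it extends all of $W^{1,s}(\Omega)$ boundedly to $W^{1,s}(\mathcal U)$. The solid $\mathcal U$ is smooth away from $0$, and near $0$ it is a cone over a connected spherical band. It is therefore a uniform domain, and hence an extension domain by Jones' theorem~\cite{Jones}.\qed

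\begin{thebibliography}{99}\small
\bibitem{BLP} N. Burq, G. Lebeau and F. Planchon, \emph{Global existence for energy critical waves in 3-D domains}, J. Amer. Math. Soc. 21 (2008), 831--845.
\bibitem{CIP} M. Cadiot, A. D. Ionescu and S. Palasek, \emph{Finite-time blow-up for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.
\bibitem{CZ} C. Castro and E. Zuazua, \emph{Concentration and lack of observability of waves in highly heterogeneous media}, Arch. Ration. Mech. Anal. 164 (2002), 39--72.
\bibitem{CM} D. Cioranescu and F. Murat, \emph{Un terme \'etrange venu d'ailleurs}, Coll\`ege de France Seminar II, Pitman, 1982, 98--138.
\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Construction de laplaciens dont une partie finie du spectre est donn\'ee}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987), 599--615.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.
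\bibitem{DM} G. Dal Maso and A. Malusa, \emph{Approximation of relaxed Dirichlet problems by boundary value problems in perforated domains}, Proc. Roy. Soc. Edinburgh A 125 (1995), 99--114.
\bibitem{DRT} A. Dekkers, A. Rozanova-Pierrat and A. Teplyaev, \emph{Mixed boundary valued problems for linear and nonlinear wave equations in domains with fractal boundaries}, Calc. Var. Partial Differential Equations 61 (2022).
\bibitem{FKM} G. W. Ford, M. Kac and P. Mazur, \emph{Statistical mechanics of assemblies of coupled oscillators}, J. Math. Phys. 6 (1965), 504--515.
\bibitem{Grillakis} M. Grillakis, \emph{Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity}, Ann. of Math. 132 (1990), 485--509.
\bibitem{Jones} P. W. Jones, \emph{Quasiconformal mappings and extendability of functions in Sobolev spaces}, Acta Math. 147 (1981), 71--88.
\bibitem{Jorgens} K. J\"orgens, \emph{Das Anfangswertproblem im Gro\ss en f\"ur eine Klasse nichtlinearer Wellengleichungen}, Math. Z. 77 (1961), 295--308.
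\bibitem{KZ} V. Kalantarov and S. Zelik, \emph{Finite-dimensional attractors for the quasi-linear strongly-damped wave equation}, J. Differential Equations 247 (2009), 1120--1155.
\bibitem{Lions} J.-L. Lions, \emph{Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, 1969.
\bibitem{PT} J. P\"oschel and E. Trubowitz, \emph{Inverse Spectral Theory}, Academic Press, 1987.
\bibitem{SGM} B. Sapoval, T. Gobron and A. Margolina, \emph{Vibrations of fractal drums}, Phys. Rev. Lett. 67 (1991), 2974--2977.
\bibitem{Segal} I. Segal, \emph{Non-linear semi-groups}, Ann. of Math. 78 (1963), 339--364.
\bibitem{SWZ} F. Shao, D. Wei and Z. Zhang, \emph{On blow-up for the supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757.
\bibitem{Sigal} I. M. Sigal, \emph{Non-linear wave and Schr\"odinger equations I}, Comm. Math. Phys. 153 (1993), 297--320.
\bibitem{SS} H. F. Smith and C. D. Sogge, \emph{On the critical semilinear wave equation outside convex obstacles}, J. Amer. Math. Soc. 8 (1995), 879--916.
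\bibitem{SW} A. Soffer and M. I. Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. 136 (1999), 9--74.
\bibitem{Tao1} T. Tao, \emph{Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE 9 (2016), 1999--2030.
\bibitem{Tao2} T. Tao, \emph{Finite time blowup for an averaged three-dimensional Navier--Stokes equation}, J. Amer. Math. Soc. 29 (2016), 601--674.
\end{thebibliography}

\end{document}
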